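\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Rem}[Th]{Remark}
\newtheorem*{PropA}{Proposition A}
\newtheorem*{PropB}{Proposition B}

\newcommand{\tb}{\textbf}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\etBr}{\text{\'et},\mathrm{Br}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
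\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}

\title{Insufficiency of the \'Etale Brauer--Manin Obstruction for Aspherical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \'etale Brauer--Manin obstruction is expected to explain every failure of the Hasse principle on curves and on torsors under abelian varieties, and there are positive results of the same kind for twists of modular curves and Hilbert modular varieties. Poonen showed that it is insufficient in general, using a variety covered by rational curves. We prove that it is also insufficient for twists of compact Shimura varieties. Over any number field containing the fifth roots of unity, we construct a form of a compact unitary Shimura variety with no rational point and with nonempty \'etale Brauer--Manin set. Hence every number field carries a smooth projective aspherical variety with these two properties.
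\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $k$. If $X$ is a torsor under an abelian variety with finite Tate--Shafarevich group, a theorem of Manin \cite{Ma} says that $X$ has a rational point as soon as its Brauer--Manin set $X(\A_k)^{\Br}$ is nonempty. The same is conjectured for curves of genus at least two \cite[Conjecture 9.1]{St}. In both cases $X$ is \emph{aspherical}, meaning that $X(\C)$ has a contractible universal cover. For a general variety, Skorobogatov \cite{Sk1} refined the Brauer--Manin set by applying it to finite \'etale covers. The resulting set $X(\A_k)^{\etBr}$ accounts for descent under all linear algebraic groups \cite{Dem, Sk2} and for the obstruction coming from the \'etale homotopy type \cite{HSch}.

Poonen \cite{Po} found the first variety with $X(k)=\emptyset$ and $X(\A_k)^{\etBr}\neq\emptyset$. Harpaz and Skorobogatov \cite{HSk} and Colliot-Th\'el\`ene, P\'al and Skorobogatov \cite{CPS} then gave surfaces, and Smeets \cite{Sm} gave examples with trivial Albanese variety. These varieties are fibred over a base with few rational points. They contain rational curves, so none of them is aspherical. For Shimura varieties, the results have pointed the other way. Helm and Voloch \cite{HV} showed that finite descent detects $S$-integral points on twists of modular curves over $\Q$, and Baldi and Grossi \cite{BG} extended this to Hilbert modular varieties. Assuming the Hodge, Tate, Fontaine--Mazur and Grothendieck--Serre conjectures, Patrikis, Voloch and Zarhin \cite{PVZ} proved that an adelic point of $\mathcal{A}_g$ surviving finite descent gives rise to a rational point, provided that one of the associated $\ell$-adic representations is absolutely irreducible.

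This leaves the question whether the \'etale Brauer--Manin obstruction is the only one for aspherical projective varieties, or at least for twists of compact Shimura varieties. We show unconditionally that the answer is negative (Theorems \ref{thm: main} and \ref{thm: all}). The smallest of our examples is a form over $\Q(\zeta_5)$ of a compact quotient of the $24$-dimensional symmetric domain of $\SU(6,4)$.

We twist a tower of Shimura varieties by the Tate module of a CM abelian variety, and change the determinant of the level structure by a sign at one prime. The resulting tower has CM points over a quadratic and a cubic extension, and these supply points over every completion. A rational point of the tower would force the sign to be a square. The main task is to control the Brauer groups of all members of the tower at once. We do so through an invariance property of the second cohomology of congruence subgroups (Proposition \ref{thm: inv}).

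\tb{Notation:} Let $\zeta=e^{2\pi i/5}$, $L=\Q(\zeta)$, $\OO=\Z[\zeta]$ and $F=\Q(\sqrt5)$. Throughout, $K\subset\C$ is a number field containing $L$, with absolute Galois group $G_K$. We write $\widehat{R}=R\otimes\widehat{\Z}$ for $R=\OO,L,F$. For an abelian variety $A$, $TA=\prod_pT_pA$ is its Tate module. Hermitian spaces are nondegenerate and relative to $L/F$, and $\SU(V)$ is an algebraic group over $F$. A congruence subgroup of such a group $G$ is the intersection of $G(F)$ with a compact open subgroup of $G(\widehat F)$. The symmetric group $S_3$ is generated by a $3$-cycle $\sigma$ and a transposition $\tau$. It acts on the lattice $W=\{x\in\Z^3: x_1+x_2+x_3=0\}$, which carries the standard inner product, of discriminant $3$. Cohomology of varieties is \'etale cohomology, and $\overline{X}$ is the base change of $X$ to $\overline{K}$. Finally,
\[
X(\A_k)^{\etBr}=\bigcap_{f:\,Y\to X}\ \bigcup_{[\xi]\in H^1(k,\Phi)}f^\xi\bigl(Y^\xi(\A_k)^{\Br}\bigr),
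\]
where $f$ runs through the torsors under finite $k$-groups $\Phi$, and $f^\xi:Y^\xi\to X$ is the twist by $\xi$.

\section{Preliminaries}

We collect here the results from the literature on which the proof depends.

\begin{Th}[Faltings {\cite{Fa}}]\label{thm: Fa}
\tb{i)} For abelian varieties $A,B$ over $K$, we have $\Hom_K(B,A)\otimes\widehat\Z=\Hom_{G_K}(TB,TA)$. \tb{ii)} Up to isomorphism, there are only finitely many polarized abelian varieties over $K$ of given dimension and degree with good reduction outside a given finite set of places.
\end{Th}

\begin{Th}\label{thm: CSP}
Let $V$ be a hermitian space of signature $(p,q)$ at some real place of $F$, and let $G=\SU(V)$. \tb{i)} If $p,q\geq1$, then $G(F)$ is dense in $G(\widehat F)$. \tb{ii)} If $p,q\geq2$, then every subgroup of finite index in a congruence subgroup of $G$ is a congruence subgroup.
\end{Th}

\begin{Rem}
Part \tb{i)} is strong approximation \cite[Theorem 7.12]{PlR}. In \tb{ii)} we have $\dim V\geq4$, and $G$ has rank at least two at a real place. Then $G(F)$ has no proper noncentral normal subgroup, and the congruence kernel is central by work of Rapinchuk and Tomanov, even if $V$ is anisotropic; see \cite[Chapter 9]{PlR}. The congruence kernel is therefore dual to the metaplectic kernel. The latter is trivial by \cite{PrR1}, since the Lie group $\SU(p,q)$ is not simply connected. See also \cite[Theorems 2 and 3]{PrR2}.
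\end{Rem}

\begin{Th}[Landherr {\cite{La}}]\label{thm: La}
Two hermitian spaces are isometric if they have the same dimension, the same signatures, and the same determinant in $F^\times/N_{L/F}(L^\times)$.
\end{Th}

By an \emph{$\OO$-variety} we mean a polarized abelian variety with an action of $\OO$ on which the Rosati involution is complex conjugation. Let $B$ be an $\OO$-variety over $K$, and put $\Lambda=H_1(B(\C),\Z)$ and $V=\Lambda\otimes\Q$. The Riemann form equals $\Tr_{L/\Q}((\zeta-\zeta^{-1})h)$ for a unique hermitian form $h$ on $V$. Consider the $\OO$-varieties $A$ with the same dimension and degree as $B$, equipped with an $\OO$-linear isomorphism of group schemes $B[4]\to A[4]$.

\begin{Th}[{\cite{Sh}, \cite[\S4]{Del}, \cite[\S\S5, 8]{Ko}}]\label{thm: mod}
These objects have a fine moduli scheme, which is smooth and quasi-projective over $K$. Let $S$ be the connected component containing the $K$-point $y_0=(B,\mathrm{id})$. Then $S(\C)=\Gamma\backslash D$, where $D$ is the symmetric domain of $\SU(V)(F\otimes\mathbb{R})$ and $\Gamma$ is the group of $\OO$-linear isometries of $\Lambda$ congruent to $1$ modulo $4$. The group $\Gamma$ acts freely on $D$, and its action on $\Lambda$ is the monodromy of the universal family. If $V$ is definite at some real place, then $S$ is projective.
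\end{Th}

\begin{Rem}
The determinant of an element of $\Gamma$ is an algebraic integer all of whose conjugates have absolute value $1$. It is thus a root of unity congruent to $1$ modulo $4$, so it equals $1$. Hence $\Gamma$ is a congruence subgroup of $\SU(V)$. For $4\mid N$, we denote by $\Gamma(N)$ the kernel of its action on $\Lambda/N\Lambda$.
\end{Rem}

The last result is needed only to remove the assumption $\zeta\in K$.

\begin{Th}[Cao--Liang {\cite[Theorem 1.1]{CL}}]\label{thm: CL}
Let $k\subset K$ be a subfield, $X$ a smooth projective variety over $K$, and $X'=\Res_{K/k}X$. The identification $X(\A_K)=X'(\A_k)$ carries $X(\A_K)^{\etBr}$ onto $X'(\A_k)^{\etBr}$.
\end{Th}

\section{Main Results}

\begin{Lem}\label{thm: M}
There is an extension $M/K$ with Galois group $S_3$ all of whose decomposition groups are cyclic.
\end{Lem}

\begin{proof}
By Hilbert's irreducibility theorem, there is an integer $t\equiv1\pmod 3$ such that $x^3+tx+1$ has Galois group $S_3$ over $K$. Let $M$ be its splitting field. If the inertia group of a prime $\mathfrak{P}$ contained $\sigma$, the polynomial would be a cube $(x-e)^3$ modulo $\mathfrak{P}$. Then $3e\equiv0$ and $e^3\equiv-1$, so $3\equiv0$ and $t\equiv3e^2\equiv0$, which is impossible. Hence every inertia group has order $1$ or $2$. In the first case the decomposition group is cyclic. In the second it equals the inertia group, which is its own normalizer.
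\end{proof}

Fix such an $M$, and let $r:G_K\to S_3$ be the corresponding surjection. Let $K_2$ and $K_3$ be the fixed fields of $\sigma$ and $\tau$. They have degrees $2$ and $3$ over $K$.

Let $A_1$ be the Jacobian of $y^2=x^5+1$ over $K$. It is an $\OO$-variety, with $\zeta$ acting through $x\mapsto\zeta x$. Let $A_2$ be the same polarized variety, with $\zeta$ acting through $x\mapsto\zeta^3x$. The eigenvalues of $\zeta$ on the two tangent spaces are $\{\zeta,\zeta^2\}$ and $\{\zeta,\zeta^3\}$. So the two CM types agree above one real place $\infty_1$ of $F$ and are opposite above the other place $\infty_2$. Consequently the hermitian lines $V_i=H_1(A_i(\C),\Q)$ have equal signs at $\infty_1$ and opposite signs at $\infty_2$. Over $\overline K$ there is no nonzero $\OO$-linear homomorphism between $A_1$ and $A_2$, and the ring of $\OO$-linear endomorphisms of $A_i$ is $\OO$. The group $G_K$ acts on $TA_i$ through a character $\psi_i:G_K\to\widehat\OO^\times$, the adelic form of the Hecke character of $A_i$.

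For $a,b\geq1$, the group $S_3$ acts on the $\OO$-variety $(A_1^a\times A_2^b)\otimes_\Z W$, which we polarize using the inner product on $W$. Let $B$ be its twist by $r$. Thus
\[
V=(V_1^a\oplus V_2^b)\otimes W,\qquad TB=(TA_1^a\oplus TA_2^b)\otimes W,\qquad \rho_B=(\psi_1^{\oplus a}\oplus\psi_2^{\oplus b})\otimes r,
\]
where $\rho_B$ is the action of $G_K$ on $TB$. The space $V$ is definite at $\infty_1$ and has signature $(2a,2b)$, up to order, at $\infty_2$. Let $G=\SU(V)$, and let $S$ be the projective variety of Theorem \ref{thm: mod}.

We now twist the congruence covers of $S$. We use the prime $31$ because it splits completely in $L$, while $-3$ is a square in $\Z_{31}$ and $-1$ is not. Let $u\in\widehat\OO^\times$ be equal to $-1$ at the places above $31$ and to $1$ elsewhere. Let $\UU$ be the group of $\OO$-linear isometries of $TB=\Lambda\otimes\widehat\Z$ congruent to $1$ modulo $4$, and put
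\[
\UU^1=\{c\in\UU:\det c=1\},\qquad \UU^u=\{c\in\UU:\det c=u\},
\]
with determinants taken over $\widehat\OO$. The set $\UU^u$ is a coset of $\UU^1$, as it contains the element acting by $\tau$ on one summand $T_{31}A_1\otimes W$ and trivially on the rest. Let $\rho$ be the action of $\pi_1(S,y_0)$ on $TB$ given by the universal family. For $g\in\pi_1(S,y_0)$ with image $s\in G_K$, set
\begin{equation}\label{eq: action}
g\cdot c=\rho(g)\,c\,\rho_B(s)^{-1}.
\end{equation}
The point $y_0$ gives a decomposition $\pi_1(S,y_0)=\pi_1(\overline S,y_0)\rtimes G_K$. In \eqref{eq: action}, the first factor acts by left multiplication by elements of $\UU^1$. The second acts by conjugation by the $\OO$-linear similitudes $\rho_B(s)$. Hence \eqref{eq: action} defines a continuous action on $\UU^u$.

For $4\mid N$, let $X_N=X_N^{a,b}$ be the finite \'etale cover of $S$ corresponding to the image of $\UU^u$ in $\Aut(\Lambda/N\Lambda)$. These covers form a tower under divisibility. Since $\Gamma$ is dense in $\UU^1$ by Theorem \ref{thm: CSP}, the variety $X_N$ is geometrically connected and
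\[
X_N(\C)=\Gamma(N)\backslash D.
\]
So $X_N$ is a $K$-form of a compact connected Shimura variety of principal level $N$. The next two statements are proved in Sections \ref{sec: rat} and \ref{sec: Br}.

\begin{PropA}
There is an $N$ such that $X_N(K)=\emptyset$.
\end{PropA}

\begin{PropB}
Suppose that $a\geq3$ and $b\geq2$. Then every $X_N$ has points over $K_2$ and over $K_3$. Moreover, there are adelic points $x_N\in X_N(\A_K)^{\Br}$ that are compatible with the maps in the tower.
\end{PropB}

\begin{Th}\label{thm: main}
Let $K$ be a number field containing $\zeta$, and let $a\geq3$ and $b\geq2$. For all sufficiently divisible $N$, the twisted Shimura variety $X=X_N^{a,b}$, which is smooth, projective and geometrically connected of dimension $4ab$, satisfies
\[
X(K)=\emptyset\qquad\text{and}\qquad X(\A_K)^{\etBr}\neq\emptyset.
\]
\end{Th}

\begin{proof}
The first assertion is Proposition \tb{A}. For the second, we show that the point $x_N$ of Proposition \tb{B} lies in $X(\A_K)^{\etBr}$. Let $f:Y\to X$ be a torsor under a finite $K$-group $\Phi$. By Theorem \ref{thm: CSP} \tb{ii)}, there is a multiple $N'$ of $N$ such that $Y$ becomes trivial over $\overline{X}_{N'}$. As $\overline{X}_{N'}$ is connected, the sections of $Y$ over $\overline{X}_{N'}$ form a torsor $\xi$ under $\Phi$ over $K$, and $Y\times_XX_{N'}\cong\xi\times_KX_{N'}$. So $Y^\xi$ becomes trivial over $X_{N'}$, and there is an $X$-morphism $X_{N'}\to Y^\xi$. It sends $x_{N'}$ to a point of $Y^\xi(\A_K)^{\Br}$ lying above $x_N$.
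\end{proof}

\begin{Th}\label{thm: all}
Over every number field $k$ there is a smooth projective geometrically connected variety $X'$ with $X'(k)=\emptyset$ and $X'(\A_k)^{\etBr}\neq\emptyset$ such that, for every embedding $k\to\C$, the universal cover of $X'(\C)$ is a bounded symmetric domain. In particular, $X'$ is aspherical.
\end{Th}

\begin{proof}
Take $K=k(\zeta)$ and $X'=\Res_{K/k}X$, with $X$ as in Theorem \ref{thm: main}. Then $X'(k)=X(K)$ is empty, and $X'(\A_k)^{\etBr}$ is nonempty by Theorem \ref{thm: CL}. Over $\C$, the variety $X'$ is a product of conjugates of $X$. Each of them is a finite \'etale cover of the variety that Theorem \ref{thm: mod} attaches to a conjugate of $B$, so its universal cover is a bounded symmetric domain.
\end{proof}

\begin{Rem}
By Proposition \tb{B}, the variety $X$ has a zero-cycle of degree one. By \cite{HSt}, the map $\pi_1(X)\to G_K$ has a section that comes from a point over every completion, although $X(K)$ is empty. Finally, $\SU(2a,2b)$ has real rank at least $4$, so the vanishing theorem below the rank \cite{BW} gives $b_1=0$ and $b_2=1$ for every connected finite \'etale cover of $\overline X$. Thus no such cover has a nonconstant morphism to an abelian variety or to a projective variety of smaller dimension.
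\end{Rem}

\section{Rational Points}\label{sec: rat}

Proposition \tb{A} comes from the following obstruction at infinite level.

\begin{Lem}\label{thm: sq}
The set $\varprojlim_N X_N(K)$ is empty.
\end{Lem}

\begin{proof}
Suppose it has an element. Let $y\in S(K)$ be the point below it, and let $A$ be the corresponding $\OO$-variety. A path from $y_0$ to $y$ in $S(\C)$ identifies $H_1(A(\C),\Z)$ with $\Lambda$ as an $\OO$-module, and hence $TA$ with $TB$. It also turns $y$ into a section $s_y:G_K\to\pi_1(S,y_0)$, and $G_K$ acts on $TA$ by $\rho\circ s_y$. Our element is then a point $c\in\UU^u$ fixed by $s_y(G_K)$. By \eqref{eq: action}, this says that $c:TB\to TA$ is a $G_K$-equivariant isomorphism.

Taking $\OO$-linear elements in Theorem \ref{thm: Fa} \tb{i)}, we get $c\in\Hom_{K,\OO}(B,A)\otimes\widehat\Z$. So the determinant on $H_1$ is not identically zero on $\Hom_{K,\OO}(B,A)$, and there is an $\OO$-linear isogeny $f:B\to A$ over $K$. Under our identification $f$ is an $L$-linear automorphism of $V$, so $\det f\in L^\times$.

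The $\OO$-linear endomorphisms of $B$ over $\overline K$ span the algebra $(M_a(L)\times M_b(L))\otimes\End(W)$, and $G_K$ acts on it through conjugation by $r$ on the last factor. Since $r$ is onto and $W\otimes\Q$ is absolutely irreducible,
\[
\End_{K,\OO}(B)\otimes\Q=M_a(L)\times M_b(L).
\]
Therefore $f^{-1}c=(g_1,g_2)\in\GL_a(\widehat L)\times\GL_b(\widehat L)$. As $W$ has rank two,
\[
u=\det c=\det f\cdot(\det g_1\det g_2)^2 .
\]
So $\det f$ is a square at every finite place of $L$ not above $31$, and hence is a square in $L$. At a place above $31$, the same equation now shows that $-1$ is a square in $\Q_{31}$, which is false.
\end{proof}

The passage to a finite level is the compactness argument familiar from the section conjecture (cf.\ \cite{Ta}).

\begin{proof}[Proof of Proposition \tb{A}]
The projective variety $S$ and its universal abelian scheme extend to a projective scheme and an abelian scheme over it, defined over $\OO_K[1/m]$ for some $m\geq1$. Every point of $S(K)$ therefore gives a polarized abelian variety with good reduction away from $m$. By Theorem \ref{thm: Fa} \tb{ii)}, there are finitely many of these. Each carries finitely many level structures, and finitely many actions of $\OO$, since $\zeta$ must act by an automorphism preserving the polarization. Hence $S(K)$ is finite, and so is every $X_N(K)$. An inverse limit of nonempty finite sets is nonempty, so Lemma \ref{thm: sq} shows that some $X_N(K)$ is empty.
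\end{proof}

\section{Brauer Classes}\label{sec: Br}

In this section $a\geq3$ and $b\geq2$. A subscript $0$ refers to the construction with $(a,b)$ replaced by $(1,1)$, and we write $Y_N=X_N^{1,1}$. Thus $V_0=(V_1\oplus V_2)\otimes W$ has signature $(2,2)$ at $\infty_2$, and $G_0=\SU(V_0)$ satisfies Theorem \ref{thm: CSP} \tb{ii)}.

Write $B=B_0\times B'$. Taking the product with $B'$ defines a $K$-morphism $S_0\to S$ that respects the base points. The map $c\mapsto c\oplus1$ from $\UU_0^u$ to $\UU^u$ is equivariant for $\pi_1(S_0)$, so it defines compatible $K$-morphisms $Y_N\to X_N$. On topological fundamental groups, these are induced by the natural embedding $j:G_0\to G$.

Fix $n\geq1$. For $G'=G$ or $G_0$, put
\[
\HH(G')=\varinjlim_\Delta H^2(\Delta,\Z/n\Z),
\]
where $\Delta$ runs through the congruence subgroups of $G'$. The group $G'(F)$ acts on $\HH(G')$ by conjugation, and a class coming from $\Delta$ is fixed by $\Delta$. Since $G'(F)$ is dense in $G'(\widehat F)$, this action extends uniquely to an action of $G'(\widehat F)$ with open stabilizers. An $F$-homomorphism $i:G_0\to G$ induces a map $i^*:\HH(G)\to\HH(G_0)$. For $\alpha\in\HH(G)$, we have
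\begin{itemize}
\item[] \tb{a)} $i^*(i(g)\alpha)=g\,i^*(\alpha)$ for all $g\in G_0(\widehat F)$,
\item[] \tb{b)} $i^*(z\alpha)=i^*(\alpha)$ for all $z$ in the closure in $G(\widehat F)$ of the centralizer of $i(G_0)$ in $G(F)$.
\end{itemize}
Both identities are clear for rational $g$ and $z$, and they follow in general by continuity.

\begin{Lem}\label{thm: add}
If $j_1,j_2:G_0\to G$ are $F$-homomorphisms whose images commute, then $(j_1j_2)^*=j_1^*+j_2^*$, where $j_1j_2$ is the pointwise product.
\end{Lem}

\begin{proof}
Represent a class by a central extension $E$ of a congruence subgroup $\Delta$ by $\Z/n\Z$. Choose a congruence subgroup $\Delta_0$ of $G_0$ that both $j_1$ and $j_2$ map into $\Delta$. The commutator in $E$ of lifts of $j_1(\gamma)$ and $j_2(\gamma')$ defines a bimultiplicative map $\Delta_0\times\Delta_0\to\Z/n\Z$. As $\Delta_0$ is finitely generated, the common kernel of all homomorphisms $\Delta_0\to\Z/n\Z$ has finite index. It is a congruence subgroup by Theorem \ref{thm: CSP} \tb{ii)}. After replacing $\Delta_0$ by this subgroup, the lifts commute. Multiplication in $E$ then defines a homomorphism $j_1^*E\times_{\Delta_0}j_2^*E\to(j_1j_2)^*E$ over $\Delta_0$, which is addition on the kernels. So $(j_1j_2)^*E$ is the Baer sum of $j_1^*E$ and $j_2^*E$.
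\end{proof}

Calegari and Emerton \cite{CE} proved that $\SL_m(\Z_p)$ acts trivially on the completed homology of $\SL_m(\Z)$ in a stable range. The next result is a partial analogue for our anisotropic groups. These have no rational unipotent elements, and we use $31$-adic ones in their place, in the manner of Mautner's lemma.

\begin{Prop}\label{thm: inv}
The group $G_0(F\otimes\Q_{31})$ acts trivially on the image of $j^*:\HH(G)\to\HH(G_0)$.
\end{Prop}

\begin{proof}
Since $a\geq3$ and $b\geq2$, we have $V=V_0\perp V_0\perp V'$ with $V'\neq0$, and $j$ is the action on the first summand. Choose $\epsilon\in F$ positive at $\infty_1$ and negative at $\infty_2$. The space $V_0$ has dimension $4$ and has signature $(2,2)$ at $\infty_2$. By Theorem \ref{thm: La}, scaling its form by $\epsilon$ does not change its isometry class. Applying this to the second summand, we obtain
\[
V=(V_0\otimes_LP)\perp V',
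\]
where $P$ is the hermitian plane with an orthogonal basis $e_1,e_2$ of norms $1,\epsilon$. Let $j_i:G_0\to G$ be the action on $V_0\otimes e_i$, so that $j_1=j$. Consider the following subgroups of $G$:
\[
Z_1=\SU\bigl((V_0\otimes e_2)\perp V'\bigr),\qquad Z_2=\SU\bigl((V_0\otimes e_1)\perp V'\bigr),\qquad Z=\SU(P).
\]
They centralize the images of $j_1$, $j_2$ and $j_1j_2$ respectively. All three hermitian spaces are indefinite at $\infty_2$, so Theorem \ref{thm: CSP} \tb{i)} applies to them. By \tb{b)} and Lemma \ref{thm: add}, the map $j_i^*$ is invariant under $Z_i(\widehat F)$, and $j_1^*+j_2^*$ is invariant under $Z(\widehat F)$.

Let $\mathfrak{l}$ be a place of $F$ above $31$. It splits in $L$, and the choice of a place $\mathfrak{L}$ above it identifies $G(F_\mathfrak{l})$ with $\SL(V\otimes_LL_\mathfrak{L})$, where $L_\mathfrak{L}=\Q_{31}$. We write its elements as block matrices with respect to $V_0\otimes e_1$, $V_0\otimes e_2$ and $V'$. For a scalar $t\in\Q_{31}^\times$ and a linear map $x:V'\otimes_LL_\mathfrak{L}\to V_0\otimes_LL_\mathfrak{L}$, put
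\[
g=\begin{pmatrix}1&t&0\\0&1&0\\0&0&1\end{pmatrix},\qquad
\nu=\begin{pmatrix}1&0&x\\0&1&0\\0&0&1\end{pmatrix},\qquad
h=\begin{pmatrix}1&0&0\\0&1&t^{-1}x\\0&0&1\end{pmatrix}.
\]
Then $g\in Z(F_\mathfrak{l})$, $\nu\in Z_2(F_\mathfrak{l})$, $h\in Z_1(F_\mathfrak{l})$, and $\nu g=g\nu=h^{-1}gh$.

Let $\alpha\in\HH(G)$ and $\beta=\nu\alpha-\alpha$. The invariance of $j_2^*$ under $\nu$ gives $j_2^*(\beta)=0$ and $j_2^*(g\beta)=j_2^*(\nu g\alpha-g\alpha)=0$. The invariance of $j_1^*+j_2^*$ under $g$, and that of $j_1^*$ under $h$, then give
\[
j_1^*(\beta)=j_1^*(g\beta)=j_1^*(h^{-1}gh\alpha)-j_1^*(g\alpha)=j_1^*(gh\alpha)-j_1^*(g\alpha).
\]
The left side does not depend on $t$. When $|t|$ is large, $h$ lies in the open stabilizer of $\alpha$, and the right side vanishes. Hence $j_1^*$ is invariant under $\nu$.

For a linear map $x$ in the opposite direction, the matrices
\[
g=\begin{pmatrix}1&0&0\\t&1&0\\0&0&1\end{pmatrix},\qquad
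\nu=\begin{pmatrix}1&0&0\\0&1&0\\x&0&1\end{pmatrix},\qquad
h=\begin{pmatrix}1&0&0\\0&1&0\\0&-t^{-1}x&1\end{pmatrix}
\]
lie in the same subgroups and satisfy the same relations. So $j_1^*$ is invariant under these $\nu$ as well. The two families of matrices $\nu$ generate the special linear group $Z_2(F_\mathfrak{l})$, which contains $j(G_0(F_\mathfrak{l}))$. The claim now follows from \tb{a)}.
\end{proof}

We turn to the points. As in \cite{HSk} and \cite{CPS}, the adelic point will lie on a finite subscheme that violates the Hasse principle. Let $\OO_{31}=\OO\otimes\Z_{31}$. It is a product of four copies of $\Z_{31}$, which complex conjugation exchanges in pairs. Let $U$ be the unitary group of the unimodular hermitian module $\OO_{31}\otimes W$, and put
\[
J=\{c\in U:\det c=1\},\qquad\Omega=\{c\in U:\det c=-1\}.
\]
Then $J\cong\SL_2(\Z_{31})^2$ is perfect as an abstract group, and $\Omega=\tau J$. We let $U$ act on $TB_0$ through the summand $T_{31}A_1\otimes W$, and trivially on the rest. Then $J\subset\UU_0^1$ and $\Omega\subset\UU_0^u$. Since $\psi_1$ is scalar, conjugation by $\rho_{B_0}(s)$ acts on $U$ as conjugation by $r(s)$.

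By \eqref{eq: action}, each $c\in\Omega$ therefore defines a compatible system of points $z(c)\in Y_N(M)$ above the base point of $S_0$, and
\begin{equation}\label{eq: gal}
s(z(c))=z(scs^{-1})\qquad\text{for }s\in\Gal(M/K)=S_3.
\end{equation}
We also write $z(c)$ for the images of these points in the $X_N$. Let $K'$ be a subfield of $M$ containing $K$, and suppose that $\gamma\in J$ commutes with $\Gal(M/K')$. Then right multiplication by $\gamma$ on $\UU_0^u$ commutes with the action of $\pi_1(S_{0,K'})$. It defines compatible automorphisms $R_\gamma$ of the varieties $Y_{N,K'}$, and $R_\gamma(z(c))=z(c\gamma)$.

Next, choose $w\in\OO_{31}$ with $w^2=-1/3$ and $\overline w=-w$. This is possible because $-3$ is a square in $\Z_{31}$. Put
\[
c_2=w(\sigma-\sigma^{-1}),\qquad c_3=\tau.
\]
On $W$, the operator $\sigma-\sigma^{-1}$ is skew-adjoint, with square $-3$ and determinant $3$. Hence $c_2$ is a self-adjoint involution of determinant $-1$, and both $c_2$ and $c_3$ lie in $\Omega$. They commute with $\sigma$ and $\tau$ respectively, and $\tau c_2\tau^{-1}=-c_2$. Put $z_2=z(c_2)$ and $z_3=z(c_3)$. By \eqref{eq: gal},
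\begin{equation}\label{eq: pts}
z_2\in Y_N(K_2),\qquad z_3\in Y_N(K_3),\qquad\tau(z_2)=R_{-1}(z_2),
\end{equation}
where $-1$ denotes the central element of $J$.

\begin{Lem}\label{thm: const}
Let $\alpha\in H^2(X_N,\mu_n)$. Then \tb{i)} the class $\alpha(z(c))\in H^2(M,\mu_n)$ is independent of $c\in\Omega$, and \tb{ii)} the class $\alpha(z_2)\in H^2(K_2,\mu_n)$ is fixed by $\tau$.
\end{Lem}

\begin{proof}
Let $\alpha_0$ be the image of $\alpha$ in $\varinjlim_{N'}H^2(Y_{N'},\mu_n)$. Fix a primitive $n$-th root of unity, and use a point $z(c_*)$ with $c_*\in\Omega$ as a base point. Since the varieties are aspherical,
\[
\varinjlim H^2(\overline X_{N'},\mu_n)=\HH(G),\qquad\varinjlim H^2(\overline Y_{N'},\mu_n)=\HH(G_0),
\]
and the pullback from the first group to the second is $j^*$. For $\gamma\in J$, the map $R_\gamma$ is the deck transformation of $\overline Y_{N'}\to\overline S_0$ given by any element of $\Gamma_0$ congruent to $(c_*\gamma c_*^{-1})^{\pm1}$ modulo $N'$, where the sign depends only on conventions. So $R_\gamma^*$ acts on $\HH(G_0)$ as an element of $G_0(F\otimes\Q_{31})$. By Proposition \ref{thm: inv}, it fixes the image of $\alpha_0$.

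By Theorem \ref{thm: CSP} \tb{ii)}, we also have $\varinjlim H^1(\overline Y_{N'},\mu_n)=\varinjlim\Hom(\Gamma_0(N'),\Z/n\Z)=0$. For $K\subset K'\subset M$, the Hochschild--Serre spectral sequence therefore gives an exact sequence
\[
0\to H^2(K',\mu_n)\to\varinjlim H^2(Y_{N',K'},\mu_n)\to\varinjlim H^2(\overline Y_{N'},\mu_n).
\]
It follows that, for $\gamma\in J$ commuting with $\Gal(M/K')$, the difference
\[
\theta_{K'}(\gamma)=R_\gamma^*\alpha_0-\alpha_0
\]
lies in $H^2(K',\mu_n)$. Every $R_\gamma^*$ fixes this subgroup pointwise, so $\theta_{K'}$ is a homomorphism.

The homomorphism $\theta_M$ is defined on the perfect group $J$, so it vanishes. Evaluating at $z(c)$, we get $\alpha(z(c\gamma))=\alpha(z(c))$ for all $\gamma\in J$. This proves \tb{i)}.

The class $\theta_{K_2}(-1)$ is killed by $2$. Its restriction to $M$ is $\theta_M(-1)=0$, so it is also killed by $[M:K_2]=3$. Hence it is zero. By \eqref{eq: pts}, we get $\tau(\alpha(z_2))=\alpha(\tau z_2)=\alpha(R_{-1}z_2)=\alpha(z_2)$, which is \tb{ii)}.
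\end{proof}

\begin{Lem}\label{thm: glob}
For every $\alpha\in H^2(X_N,\mu_n)$, there is a class $\beta\in H^2(K,\mu_n)$ whose restrictions to $K_2$ and $K_3$ are $\alpha(z_2)$ and $\alpha(z_3)$.
\end{Lem}

\begin{proof}
Write $\alpha_i=\alpha(z_i)$. By Lemma \ref{thm: const} \tb{i)}, the classes $\alpha_2$ and $\alpha_3$ have the same restriction $\alpha_M$ to $M$. By the same statement and \eqref{eq: gal}, $\alpha_M$ is fixed by $S_3$. Put
\[
\beta=\cores_{K_3/K}\alpha_3-\cores_{K_2/K}\alpha_2 .
\]
We have $K_2\otimes_KK_3=M$, $K_2\otimes_KK_2=K_2\times K_2$ and $K_3\otimes_KK_3=K_3\times M$. The double coset formula and Lemma \ref{thm: const} \tb{ii)} give
\begin{align*}
\res_{K_2/K}\beta&=\cores_{M/K_2}\alpha_M-(\alpha_2+\tau\alpha_2)=3\alpha_2-2\alpha_2=\alpha_2,\\
\res_{K_3/K}\beta&=\alpha_3+\cores_{M/K_3}(\sigma\alpha_M)-\cores_{M/K_3}\alpha_M=\alpha_3.\qedhere
\end{align*}
\end{proof}

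\begin{proof}[Proof of Proposition \tb{B}]
The first assertion follows from \eqref{eq: pts}. Let $v$ be a place of $K$. By Lemma \ref{thm: M}, a decomposition group at $v$ is conjugate to a subgroup of $\langle\sigma\rangle$ or of $\langle\tau\rangle$. So we can fix a $K$-embedding $K_i\to K_v$ with $i=2$ or $3$. Let $x_{N,v}\in X_N(K_v)$ be the image of $z_i$. As $X_N$ is projective, $x_N=(x_{N,v})_v$ is an adelic point, and these points are compatible as $N$ varies.

The group $\Br(X_N)$ is torsion. By the Kummer sequence, each of its elements is the image of a class $\alpha\in H^2(X_N,\mu_n)$ for some $n$. Let $\beta$ be as in Lemma \ref{thm: glob}. For every $v$, the class $\alpha(x_{N,v})$ is the restriction of $\beta$ to $K_v$. By global reciprocity,
\[
\sum_v\mathrm{inv}_v\,\alpha(x_{N,v})=\sum_v\mathrm{inv}_v\,\beta=0.
\]
Hence $x_N\in X_N(\A_K)^{\Br}$.
\end{proof}

\section{Future Directions}

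Our varieties are aspherical in the complex topology but not in the \'etale sense. Indeed, $\pi_1(\overline X)$ is an open subgroup of $G(\widehat F)$, so it contains elements of finite order. We do not know whether the \'etale Brauer--Manin obstruction can be insufficient for an \'etale $K(\pi,1)$. The method says nothing about curves, where the congruence subgroup property fails, or about simply connected varieties.

The level $N$ in Theorem \ref{thm: main} comes from a compactness argument, and it would be useful to have an explicit value. The bounds $a\geq3$ and $b\geq2$ enter only through Proposition \ref{thm: inv}. If $G_0(F\otimes\Q_{31})$ acts trivially on all of $\HH(G_0)$, then the fourfolds $Y_N$ of sufficiently divisible level are already counterexamples. Finally, Lemma \ref{thm: sq} depends on the twist by $r$, and one may ask whether the same phenomenon occurs on an untwisted canonical model.

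\end{document}
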